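\documentclass[a4paper,10pt,reqno]{amsart}
\usepackage[body={13cm,21cm}]{geometry}
\usepackage{amssymb}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{exa}[equation]{Example}
\newtheorem{rem}[equation]{Remark}

\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\NS}{NS}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\alb}{alb}
\DeclareMathOperator{\fil}{fil}
\DeclareMathOperator{\rsw}{rsw}
\DeclareMathOperator{\Tr}{Tr}
\def\Q{{\mathbb Q}}
\def\Z{{\mathbb Z}}
\def\G{{\mathbb G}}
\def\A{{\mathbb A}}
\def\F{{\mathbb F}}

\begin{document}

\title[Finite Brauer--Manin Obstructions]
{Finite Brauer--Manin Obstructions for Projective Varieties}
\author{Claude}
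\date{Autonomous unpublished manuscript}


\maketitle

\section*{\it Abstract}

We prove that the Brauer--Manin set of any smooth projective variety
over a number field is cut out by the classes of finite abelian descent
together with a finite subgroup of the Brauer group. The Tate conjecture
is not assumed. In particular, this set is open and closed whenever the
geometric Picard group is torsion free. As an application,
Colliot-Th\'el\`ene's local-global conjecture for the cohomology classes
of zero-cycles holds away from finitely many primes, for every such
variety whose Albanese variety has finite Tate--Shafarevich group, with
no condition on the Picard group.

\bigskip

{\it MSC classification} : 14G12, 14F22, 14C25, 11G25, 11G35

\bigskip

{\it Keywords} : Brauer--Manin obstruction, transcendental Brauer group,
zero-cycle, Albanese kernel, refined Swan conductor.

\section*{Introduction}

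The Brauer--Manin set $X(\A_k)^{\Br}$ of a smooth projective variety $X$
over a number field $k$ is defined in \cite{Ma} by one condition for each
element of $\Br(X)$. If it is empty, compactness shows that finitely many
of the conditions suffice. If it is not empty, the usual way to reduce to
finitely many transcendental conditions is to prove that the
transcendental Brauer group is finite. Skorobogatov and Zarhin \cite{SZ}
did this for abelian varieties and K3 surfaces. In general it is an open
problem, tied to the Tate conjecture for divisors.

When $\Pic(\bar X)$ is torsion free, Swinnerton-Dyer asked whether
$$X(\A_k)^{\Br}=Z\times\prod_{v\notin S}X(k_v)$$
with $Z$ open and closed, where $S$ consists of the archimedean places
and the places of bad reduction (see \cite{CS13}). Colliot-Th\'el\`ene
and Skorobogatov \cite{CS13} obtained such a description, with a larger
finite set $S$, under the assumption that the transcendental Brauer group
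is finite. Bright and Newton \cite{BN} showed that $S$ does have to be
enlarged. They also proved, without that assumption, that only finitely
many places are involved. In this paper we show that only finitely many
\emph{classes} are involved, so that $Z$ is open and closed. More
generally, for arbitrary $X$, finitely many classes account for the whole
difference between the Brauer--Manin obstruction and finite abelian
descent. Their number stays bounded over the extensions of $k$ of bounded
degree (Theorems \ref{index} and \ref{main}).

The proof rests on a local statement. Colliot-Th\'el\`ene \cite{CT95}
conjectured that the Albanese kernel of a variety over a $p$-adic field
is the sum of a finite group and a divisible group. Saito and Sato
\cite{SS} established the prime-to-$p$ part, and the $p$-part is known
for special varieties such as certain products of curves (see \cite{RS}
and \cite{GL}). We prove that the Albanese kernel is always finite modulo
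Brauer equivalence, with an exponent that does not depend on the place
(Theorem \ref{local}).

Section 1 sets up a concrete form of Murre's Albanese projector
\cite{Mu}. Section 2 contains the local theorem. There we use the work of
Bloch and Kato \cite{BK} at a fixed place, and at almost all places we
combine the projector with the evaluation formula of \cite{BN}. The
consequences for the Brauer--Manin set are drawn in Section 3, and those
for zero-cycles in Section 4.

We fix the following notation. Throughout, $X$ is a smooth, projective,
geometrically integral variety of dimension $d\geq1$ over a number field
$k$. Its Albanese variety is $A$, with dual $A^\vee=\Pic^0_X$. For a
field $F\supseteq k$ we write $X_F$ for the base change to $F$, and
$\bar X$ for the base change to an algebraic closure of the field under
discussion. Let $A_0(X_F)\subset\CH_0(X_F)$ be the subgroup of degree
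zero and put
$$T(X_F)=\ker[\alb:A_0(X_F)\longrightarrow A(F)].$$
Let $t$ be the order of the torsion subgroup of $\NS(\bar X)$, and let
$\Pic^\tau(\bar X)$ be the inverse image of this subgroup in
$\Pic(\bar X)$. The Hochschild--Serre spectral sequence gives a map
$$r:\ \Br_1(X_F)=\ker[\Br(X_F)\to\Br(\bar X)]\longrightarrow
H^1(F,\Pic(\bar X))$$
whose kernel is the image of $\Br(F)$. We define
$$\Br_\tau(X_F)=r^{-1}\bigl(\text{image of }H^1(F,\Pic^\tau(\bar X))\bigr).$$
Over a number field these are the classes that correspond to descent
under finite commutative group schemes (see \cite[Theorem 6.1.2]{Sk}).

The value of $\alpha\in\Br(X_F)$ on $z\in\CH_0(X_F)$ is written
$\alpha(z)\in\Br(F)$. If $F$ is a local field, we regard it as an element
of $\Q/\Z$. For a subset $B\subseteq\Br(X)$ we put
$$X(\A_k)^B=\Bigl\{(x_v)\in\prod_vX(k_v):\ \sum_v\alpha(x_v)=0
\ \text{ for all }\alpha\in B\Bigr\}.$$
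Purity, corestriction and the other general facts on Brauer groups that
we use can be found in \cite{CS21}.

\section{Construction of the Albanese correspondence}

In this section we construct a correspondence on $X$ that passes through
a curve and acts on $A$ as multiplication by an integer. The construction
is classical (see \cite{Mu}). We give the details because its actions on
zero-cycles, on differential forms and on Brauer classes are needed
together.

Let $i:C\to X$ be a smooth complete intersection curve for some
projective embedding, with $C=X$ if $d=1$. It is geometrically integral.
Let $J$ be its Jacobian. By the Lefschetz theorem, $i_*:J\to A$ is
surjective. For every field $F\supseteq k$ we view $A_0(C_F)$ as a
subgroup of $J(F)$.

\begin{lem}\label{corr}
There are an integer $m\geq1$, a homomorphism $s:A\to J$ with
$i_*\circ s=m$, and a smooth geometrically integral divisor
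$W\subset X\times C$ with the following properties. Here $q:W\to X$ and
$h:W\to C$ are the projections, and $g=i\circ h$.

(1) The map $q$ is finite \'etale and surjective over a dense open subset
$V$ of $X$.

(2) For every field $F\supseteq k$ and every $z\in A_0(X_F)$, one has
$h_*q^*z=s(\alb z)$ in $J(F)$.

(3) For every $\omega\in H^0(X,\Omega^1_X)$, one has
$\Tr_q(g^*\omega)=m\omega$ on $V$.
\end{lem}

\begin{proof}
Poincar\'e reducibility gives $s_0:A\to J$ with $i_*\circ s_0=m_0\geq1$.
Choose a finite Galois extension $k'/k$ over which $C$ has a point $x_0$.
The morphism
$$X_{k'}\longrightarrow J_{k'},\qquad x\longmapsto s_0(\alb([x]-[x_0]))$$
is then given by a line bundle on $(X\times C)_{k'}$. Let $\mathcal L$ be
its norm to $X\times C$, and put $s=[k':k]s_0$ and $m=[k':k]m_0$. For a
cycle $z=\sum n_j[x_j]$ of degree zero over an algebraically closed
field, we get
$$\sum n_j\,[\mathcal L|_{x_j\times C}]=s(\alb z).$$
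The left side is unchanged if $\mathcal L$ is tensored with line bundles
coming from $X$ and from $C$. So we may assume that $\mathcal L$ is very
ample, and take for $W$ a smooth member of its linear system. It is
geometrically connected because $\dim(X\times C)\geq2$, and it meets
every curve $x\times C$. This gives (1).

To prove (2) we may assume that $F$ is algebraically closed and, by the
moving lemma, that $z$ is supported on $V$. Then (2) is the displayed
formula.

Let $a:\bar X\to\bar A$ be an Albanese morphism. By (2), the map
$$x\longmapsto\sum_{q(w)=x}a(g(w))-m\,a(x)$$
is constant on $\bar V$. Pulling back an invariant form $\eta$ on
$\bar A$ gives $\Tr_q(g^*a^*\eta)=m\,a^*\eta$. Every global $1$-form on
$\bar X$ is of the form $a^*\eta$, so (3) follows.
\end{proof}

We fix these data and put $\pi_*=g_*q^*$, an endomorphism of
$\CH_0(X_F)$. By Lemma \ref{corr} (2), it kills $T(X_F)$ and satisfies
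$\alb(\pi_*z)=m\alb(z)$. Hence
\begin{equation}\label{proj}
mz-\pi_*z\in T(X_F)\quad\text{and}\quad\pi_*\pi_*z=m\,\pi_*z
\qquad\text{for all }z\in A_0(X_F).
\end{equation}

\begin{lem}\label{dual}
For every field $F\supseteq k$ there is a homomorphism
$$\pi^*:\Br(X_F)\longrightarrow\Br_1(X_F),$$
compatible with extension of $F$, such that
$(\pi^*\alpha)(z)=\alpha(\pi_*z)$ for all $z\in\CH_0(X_F)$.
\end{lem}

\begin{proof}
Let $\pi^*\alpha$ be the corestriction of $g^*\alpha$ from $F(W)$ to
$F(X)$. Since $W$ is proper, $g^*\alpha$ has no residue at any discrete
valuation of $F(W)$ that is trivial on $F$. Residues are compatible with
corestriction, so $\pi^*\alpha\in\Br(X_F)$ by purity. The construction
commutes with extension of $F$. As $g$ factors through $C$ and
$\Br(\bar C)=0$, we get $\pi^*\alpha\in\Br_1(X_F)$.

Over $V$, the corestriction is the trace along a finite \'etale map, and
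this trace commutes with restriction to closed points. This proves the
formula for cycles supported on $V$. The moving lemma gives the general
case.
\end{proof}

For an abelian variety $G$ over a $p$-adic field $K$, we write
$$\langle\ ,\ \rangle_G:G(K)\times H^1(K,G^\vee)\longrightarrow\Q/\Z$$
for Tate's pairing. A homomorphism and its dual are adjoint for these
pairings. Lichtenbaum \cite{Li} proved that, on a curve, the pairing
between cycles of degree zero and Brauer classes is induced by Tate's
pairing for the Jacobian. We normalize the sign accordingly. The next
lemma is the well-known extension to higher dimension (compare
\cite{Ma}).

\begin{lem}\label{alg}
Let $K\supseteq k$ be a $p$-adic field.

(1) If $\alpha\in\Br_1(X_K)$ and $r(\alpha)$ is the image of
$a\in H^1(K,A^\vee)$, then $\alpha(z)=\langle\alb z,a\rangle_A$ for all
$z\in A_0(X_K)$.

(2) If $\alpha\in\Br_\tau(X_K)$ and $z\in T(X_K)$, then $t\,\alpha(z)=0$.
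\end{lem}

\begin{proof}
By \cite{AK} there is a smooth, projective, geometrically integral curve
$j:D\hookrightarrow X_K$ that contains the support of a cycle
representing $z$. Let $J_D$ be its Jacobian. Then
$$\alpha(z)=(j^*\alpha)(z)=\langle z,j^*a\rangle_{J_D}
=\langle\alb z,a\rangle_A.$$
This is (1). Since $t\Pic^\tau(\bar X)\subseteq\Pic^0(\bar X)$, part (2)
follows by applying (1) to $t\alpha$.
\end{proof}

\section{The Albanese kernel over local fields}

In this section we extend Lemma \ref{alg} (2) to the whole Brauer group.
Until Theorem \ref{local}, $K$ denotes a finite extension of $k_v$ for a
finite place $v$ above a prime $p$. We first treat a fixed field $K$,
with no assumption on the reduction of $X$.

\begin{lem}\label{primetop}
There is an integer $N_1\geq1$ such that $N_1\alpha(z)=0$ for all
$z\in A_0(X_K)$ and all $\alpha\in\Br(X_K)$ of order prime to $p$.
\end{lem}

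\begin{proof}
By \cite[Theorem 6.5]{dJ} there is an alteration $f:X'\to X_K$, where
$X'$ is smooth, projective and geometrically integral over a finite
extension of $K$ and has a projective strictly semistable model. For such
a variety, Saito and Sato \cite{SS} proved that
$A_0(X')=\Phi\oplus\Delta$, where $\Phi$ is finite and $\Delta$ is
divisible by every integer prime to $p$. Put $N_1=\deg(f)\cdot\#\Phi$.
Since $f_*f^*=\deg(f)$, we have $N_1A_0(X_K)\subseteq f_*\Delta$. Classes
of order prime to $p$ vanish on $f_*\Delta$.
\end{proof}

The groups $H^j(X_K,\mu_{p^n})$ are finite, and their inverse limit
$H^j(X_K,\Z_p(1))$ is a finitely generated $\Z_p$-module. For
$\xi\in H^2(X_K,\Z_p(1))$, let $\xi_n\in\Br(X_K)[p^n]$ be the Brauer
class of its reduction modulo $p^n$. Thus $p\,\xi_{n+1}=\xi_n$.

\begin{lem}\label{derham}
For all $\xi\in H^2(X_K,\Z_p(1))$, $z\in T(X_K)$ and $n\geq1$, one has
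$\xi_n(z)=0$.
\end{lem}

\begin{proof}
It is enough to find a nonzero integer that kills $\xi_n(z)$ for all $n$,
because these elements are $p$-primary and $\xi_n(z)=p^j\xi_{n+j}(z)$ for
all $j$.

Choose a curve $D\subseteq X_K$ carrying $z$, as in the proof of Lemma
\ref{alg}. Let $H$ be an ample line bundle on $X$. Replacing $\xi$ by
$$\deg(H|_D)\,\xi-\deg(\xi|_{\bar D})\,c_1(H)$$
multiplies every $\xi_n$ by the positive integer $\deg(H|_D)$. So we may
assume that $\xi|_{\bar D}=0$. The Hochschild--Serre spectral sequence
then attaches to $\xi|_D$ a class
$$\eta\in H^1(K,H^1(\bar D,\Z_p(1)))=H^1(K,T_pJ_D^\vee).$$
Let $G$ be the identity component of the kernel of $J_D\to A_K$, and let
$\eta'\in H^1(K,T_pG^\vee)$ be the image of $\eta$. We claim that $\eta'$
defines a de Rham extension of $\Q_p$ by $V_pG^\vee$.

Let $E=H^2(\bar X,\bar D;\Q_p(1))=H^2_c(\bar X\setminus\bar D,\Q_p(1))$.
The boundary map of the pair $(\bar X,\bar D)$ gives an injection
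$$V_pG^\vee=\operatorname{coker}\bigl[H^1(\bar X,\Q_p(1))\to
H^1(\bar D,\Q_p(1))\bigr]\hookrightarrow E.$$
The boundary of $\xi|_D$ in $H^3(X_K,D;\Z_p(1))$ is zero, since $\xi|_D$
comes from $X_K$. The boundary map induces a morphism of
Hochschild--Serre spectral sequences, so the image of $\eta'$ in
$H^1(K,E)$ is zero. Hence, with rational coefficients, $\eta'$ is
represented by a cocycle $\sigma\mapsto\sigma y-y$ with $y\in E$. The
corresponding extension is the subrepresentation
$$V_pG^\vee+\Q_p\cdot(y,1)\ \subseteq\ E\oplus\Q_p.$$
The $p$-adic \'etale cohomology of every variety over $K$ is de Rham (see
\cite{Be}), so $E$ is de Rham by Poincar\'e duality. This proves the
claim.

By \cite[Example 3.11]{BK}, the group $H^1_g(K,V_pG^\vee)$ of de Rham
extensions is the image of $G^\vee(K)\otimes\Q$ under the Kummer map.
Therefore a nonzero integer $b$, independent of $n$, kills the image
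$a_n'$ of $\eta'$ under
$$H^1(K,T_pG^\vee)\longrightarrow H^1(K,G^\vee[p^n])\longrightarrow
H^1(K,G^\vee).$$
Define $a_n\in H^1(K,J_D^\vee)$ from $\eta$ in the same way. It maps to
$a_n'$, and its image in $H^1(K,\Pic(\bar D))$ is $r(\xi_n|_D)$. Since
$\alb z=0$, there is an integer $b'\geq1$ with $b'z\in G(K)$. Then
$$b'\xi_n(z)=\langle b'z,a_n\rangle_{J_D}=\langle b'z,a_n'\rangle_G.$$
So $bb'$ kills $\xi_n(z)$ for all $n$, as required.
\end{proof}

\begin{prop}\label{fixed}
There is an integer $N_K\geq1$ such that $N_K\,\alpha(z)=0$ for all
$\alpha\in\Br(X_K)$ and $z\in T(X_K)$.
\end{prop}

\begin{proof}
The group $H^2(X_K,\Q_p/\Z_p(1))$ maps onto the $p$-primary part of
$\Br(X_K)$. The cokernel of
$$H^2(X_K,\Z_p(1))\otimes\Q_p/\Z_p\longrightarrow H^2(X_K,\Q_p/\Z_p(1))$$
is the torsion subgroup of $H^3(X_K,\Z_p(1))$, which has finite order
$N_2$. So for $p$-primary $\alpha$, the class $N_2\alpha$ is of the form
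$\xi_n$. By Lemmas \ref{primetop} and \ref{derham} we can take
$N_K=N_1N_2$.
\end{proof}

This argument gives no control of $N_K$ as $p$ varies. For that we use
Kato's filtration \cite{Ka}. The facts we need are collected in the next
statement, which is taken from \cite[Theorems A and B, \S2 and \S5]{BN}.
Let $\mathfrak o_K$ be the ring of integers of $K$, with uniformizer
$\varpi$, residue field $\kappa$ and ramification index $e$ over $\Q_p$.
Suppose that two $\mathfrak o_K$-points $P$ and $Q$ of a smooth
$\mathfrak o_K$-scheme agree modulo $\varpi^n$. Then the derivation
$$[PQ]_n:\ f\longmapsto\varpi^{-n}(f(Q)-f(P))\bmod\varpi$$
is a tangent vector to the special fibre at the reduction $P_0$ of $P$.
For fixed $P$, every $\kappa$-rational tangent vector at $P_0$ arises in
this way.

\begin{thm}[Kato, Bright--Newton]\label{bn}
Let $\mathcal X$ be a smooth projective model of $X_K$ over
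$\mathfrak o_K$, with geometrically integral special fibre $Y$. The group
$\Br(X_K)$ has an exhaustive filtration
$\fil_0\subseteq\fil_1\subseteq\cdots$, and $\fil_0$ contains all classes
of order prime to $p$. There are homomorphisms
$$\partial:\fil_0\to H^1(Y,\Q/\Z),\qquad
\rsw_n:\fil_n\to\Omega^2_{\kappa(Y)}\oplus\Omega^1_{\kappa(Y)}
\quad(n\geq1),$$
compatible with unramified extension of $K$, such that
$\ker(\rsw_n)=\fil_{n-1}$ and the following hold.

(1) For $\chi\in H^1(\mathcal X,\Z/n)$, the class $\chi\cup\varpi$ lies
in $\fil_0$ and $\partial(\chi\cup\varpi)=\chi|_Y$. A class in
$\ker\partial$ vanishes at every closed point of $X_K$.

(2) If $\rsw_n(\alpha)=(\theta,\beta)$, then $d\beta=\pm n\theta$. If
moreover $n>ep/(p-1)$, then $p\alpha\in\fil_{n-e}$ and
$\rsw_{n-e}(p\alpha)=(u\theta,u\beta)$, where $u\in\kappa^\times$ is the
reduction of $p/\varpi^e$.

(3) If $\rsw_n(\alpha)=(\theta,\beta)$ and
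$P\in\mathcal X(\mathfrak o_K)$, then $\beta$ is regular at $P_0$. For
every $Q\in\mathcal X(\mathfrak o_K)$ that agrees with $P$ modulo
$\varpi^n$,
$$\alpha(Q)-\alpha(P)=\frac1p\Tr_{\kappa/\F_p}\beta([PQ]_n).$$
\end{thm}

The data of Lemma \ref{corr} spread out. So we can fix a finite set $S_0$
of places of $k$, containing the archimedean places and those dividing
$mt$, such that the following conditions hold over the ring of
$S_0$-integers.

\smallskip

1) The variety $X$ has a smooth projective model $\mathcal X$ with
geometrically integral fibres, and the formation of
$H^0(\mathcal X,\Omega^1)$ commutes with base change.

2) The set $V$ extends to an open subscheme
$\mathcal V\subseteq\mathcal X$ that meets every fibre. The maps $q$ and
$g$ on $q^{-1}(V)$ extend to a finite \'etale map
$q:\mathcal W\to\mathcal V$ and a morphism $g:\mathcal W\to\mathcal X$.

\smallskip

The identity of Lemma \ref{corr} (3) holds on $\mathcal V$, because
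$\Omega^1$ is locally free there. By condition 1), every fibre $Y$ of
$\mathcal X$ therefore satisfies
\begin{equation}\label{trace}
\Tr_q(g^*\beta)=m\beta\ \text{ on }Y\cap\mathcal V
\qquad\text{for all }\beta\in H^0(Y,\Omega^1_Y).
\end{equation}

\begin{lem}\label{tame}
Suppose that $v\notin S_0$ and $e<p-1$. Then
$m\alpha-\pi^*\alpha\in\fil_0$ for every $\alpha\in\Br(X_K)$.
\end{lem}

\begin{proof}
Put $\gamma=m\alpha-\pi^*\alpha$. For every finite extension $K'/K$ and
every $z\in A_0(X_{K'})$, Lemma \ref{dual} and (\ref{proj}) give
\begin{equation}\label{orth}
\gamma(\pi_*z)=\alpha(m\,\pi_*z-\pi_*\pi_*z)=0.
\end{equation}
We show that any class $\gamma$ which vanishes on all these cycles
$\pi_*z$ lies in $\fil_0$.

Suppose that $\gamma\in\fil_n\setminus\fil_{n-1}$ with $n\geq1$. If
$p\mid n$, then $n\geq p>ep/(p-1)$. In that case Theorem \ref{bn} (2)
gives $p\gamma\in\fil_{n-e}\setminus\fil_{n-e-1}$, and $n-e$ is positive
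and prime to $p$. After replacing $\gamma$ by $p\gamma$ if necessary, we
may thus assume that $p\nmid n$.

Write $\rsw_n(\gamma)=(\theta,\beta)$. This pair is not zero and
$d\beta=\pm n\theta$, so $\beta\neq0$. Theorem \ref{bn} (3), applied over
all unramified extensions of $K$, shows that $\beta\in H^0(Y,\Omega^1_Y)$.
After an unramified extension of $K$, there is a point
$P_0\in\mathcal V(\kappa)$ at which $\beta$ does not vanish and whose
fibre under $q$ consists of $\kappa$-points. Since $p\nmid m$, there is a
tangent vector $\nu$ at $P_0$ with
$$\Tr_{\kappa/\F_p}(m\beta(\nu))\neq0.$$
Choose lifts $P,Q\in\mathcal V(\mathfrak o_K)$ of $P_0$ that agree modulo
$\varpi^n$ and satisfy $[PQ]_n=\nu$.

As $q$ is finite \'etale, the fibres over $P$ and $Q$ consist of points
$P_j,Q_j\in\mathcal W(\mathfrak o_K)$, numbered so that $P_j$ and $Q_j$
agree modulo $\varpi^n$. The vectors $\nu_j=[P_jQ_j]_n$ are the lifts of
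$\nu$ to the points above $P_0$, and $[g(P_j)g(Q_j)]_n=dg(\nu_j)$. By
Theorem \ref{bn} (3) and (\ref{trace}),
\begin{align*}
\gamma(\pi_*([Q]-[P]))&=\sum_j\bigl(\gamma(g(Q_j))-\gamma(g(P_j))\bigr)\\
&=\frac1p\Tr_{\kappa/\F_p}\sum_j(g^*\beta)(\nu_j)
=\frac1p\Tr_{\kappa/\F_p}(m\beta(\nu))\neq0.
\end{align*}
This contradicts (\ref{orth}).
\end{proof}

\begin{prop}\label{good}
Suppose that $v\notin S_0$ and $e<p-1$. Then $t\,\alpha(z)=0$ for all
$\alpha\in\Br(X_K)$ and $z\in T(X_K)$.
\end{prop}

\begin{proof}
First let $\alpha\in\fil_0$. By proper base change, $\partial\alpha$ is
the restriction of some $\chi\in H^1(\mathcal X_{\mathfrak o_K},\Z/n)$.
Theorem \ref{bn} (1) shows that $\alpha$ and $\chi\cup\varpi$ take the
same value on every zero-cycle. The element
$\chi\cup\varpi\in H^2(X_K,\mu_n)$ vanishes on $\bar X$. Hence its Brauer
class is algebraic, and its image under $r$ comes from
$$H^1(K,H^1(\bar X,\mu_n))=H^1(K,\Pic(\bar X)[n]).$$
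So this class lies in $\Br_\tau(X_K)$, and $t\,\alpha(z)=0$ by Lemma
\ref{alg} (2). This covers all classes of order prime to $p$.

Now let $\alpha$ be $p$-primary. Since $\pi_*z=0$, we have
$m\,\alpha(z)=(m\alpha-\pi^*\alpha)(z)$. By Lemma \ref{tame} and the
first case, $mt\,\alpha(z)=0$. As $p\nmid mt$, we get $\alpha(z)=0$.
\end{proof}

The two propositions combine to give the uniform bound.

\begin{thm}\label{local}
For every $\delta\geq1$ there is an integer $N\geq1$ such that
$$N\,\alpha(z)=0\qquad\text{for all }\alpha\in\Br(X_K)
\text{ and }z\in T(X_K),$$
for every place $v$ of $k$ and every extension $K/k_v$ of degree at most
$\delta$. For all but finitely many $v$, the same holds with $t$ in place
of $N$.
\end{thm}

\begin{proof}
Let $S$ be the union of $S_0$ and the set of places above primes
$p\leq\delta[k:\Q]+1$. For $v\notin S$, Proposition \ref{good} applies. A
$p$-adic field has only finitely many extensions of degree at most
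$\delta$, so the finite places in $S$ give rise to finitely many fields
$K$. Take for $N$ the product of $2t$ and the corresponding integers
$N_K$ of Proposition \ref{fixed}. The factor $2$ covers the archimedean
places.
\end{proof}

Let $\overline T(X_{k_v})$ be the quotient of $T(X_{k_v})$ by the
subgroup of cycles on which every element of $\Br(X_{k_v})$ vanishes.

\begin{cor}\label{finite}
The group $\overline T(X_{k_v})$ is finite for every $v$. If
$\NS(\bar X)$ is torsion free, then it is zero for almost all $v$.
\end{cor}

\begin{proof}
Every torsion abelian group $R$ with $R[n]$ finite satisfies
\begin{equation}\label{count}
\#(R/nR)\leq\#R[n].
\end{equation}
Indeed, any finite subset of $R/nR$ comes from a finite subgroup
$R'\subseteq R$, and $\#(R'/nR')=\#R'[n]$. The group $\Br(X_{k_v})[N]$ is
a quotient of $H^2(X_{k_v},\mu_N)$, which is finite. So $\Br(X_{k_v})/N$
is finite, and $\overline T(X_{k_v})$ embeds in its dual by Theorem
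\ref{local}. The second assertion is the case $t=1$ of that theorem.
\end{proof}

\section{The Brauer--Manin set}

We now return to number fields. The classes in the following definition
either exclude all adelic points or exclude none.

\begin{definition}
For a finite extension $L/k$, let $\Br_c(X_L)$ be the group of
$\alpha\in\Br(X_L)$ that vanish on $A_0(X_{L_w})$ for every place $w$ of
$L$.
\end{definition}

\begin{thm}\label{index}
For every $\delta\geq1$ there is a constant $c=c(X,\delta)$ such that
$$[\Br(X_L):\Br_\tau(X_L)+\Br_c(X_L)]\leq c$$
for every extension $L/k$ of degree at most $\delta$.
\end{thm}

\begin{proof}
Let $N$ be as in Theorem \ref{local}, and let $\alpha\in\Br(X_L)$. For
every place $w$ of $L$ and every $z\in A_0(X_{L_w})$, Lemma \ref{dual}
and (\ref{proj}) give
$$(Nm\alpha-N\pi^*\alpha)(z)=N\,\alpha(mz-\pi_*z)=0.$$
Since $\pi^*\alpha$ is algebraic, it follows that
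$$Nm\Br(X_L)\subseteq\Br_1(X_L)+\Br_c(X_L).$$
The quotient $\Br(X_L)/\Br_1(X_L)$ embeds in $\Br(\bar X)$. Applying
(\ref{count}) to it, we obtain
$$[\Br(X_L):\Br_1(X_L)+\Br_c(X_L)]\leq\#\Br(\bar X)[Nm]
\leq\#H^2(\bar X,\mu_{Nm}).$$

It remains to compare $\Br_1$ with $\Br_\tau$. The group
$\Lambda=\Pic(\bar X)/\Pic^\tau(\bar X)$ is a lattice of some rank
$\rho$, on which the Galois group of $k$ acts through a finite group of
some order $b$. The quotient $\Br_1(X_L)/\Br_\tau(X_L)$ embeds in
$H^1(L,\Lambda)$. The latter is killed by $b$, so it is a quotient of
$H^0(L,\Lambda/b\Lambda)$. We can therefore take
$c=b^\rho\cdot\#H^2(\bar X,\mu_{Nm})$.
\end{proof}

\begin{thm}\label{main}
There is a finite subgroup $B\subseteq\Br(X)$ such that
$$X(\A_k)^{\Br}=X(\A_k)^{\Br_\tau(X)}\cap X(\A_k)^B.$$
The same holds over every extension $L/k$ of degree at most $\delta$,
with a group $B\subseteq\Br(X_L)$ that has at most $c(X,\delta)$
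generators.
\end{thm}

\begin{proof}
We work over $L$ and may assume that $X(\A_L)\neq\emptyset$. For
$\alpha\in\Br_c(X_L)$, the sum $\sum_w\alpha(x_w)$ does not depend on the
adelic point $(x_w)$. If this sum is nonzero for some such $\alpha$, let
$B$ be generated by $\alpha$. Then both sides are empty. Otherwise
$\Br_c(X_L)$ imposes no condition, and we let $B$ be generated by
representatives of the cosets counted in Theorem \ref{index}. In both
cases $B$ is finite, because $\Br(X_L)$ is a torsion group.
\end{proof}

We can now say exactly when a finite subgroup is enough by itself. The
new implication is from (3) to (1). The implication from (2) to (3) is
known (compare \cite{Ha}), and we recall the argument.

\begin{cor}\label{open}
Suppose that $X(\A_k)^{\Br}\neq\emptyset$. The following are equivalent.

(1) $X(\A_k)^{\Br}=X(\A_k)^B$ for a finite subgroup $B\subseteq\Br(X)$.

(2) $X(\A_k)^{\Br}=Z\times\prod_{v\notin S}X(k_v)$ for a finite set $S$
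of places and an open and closed subset $Z$ of $\prod_{v\in S}X(k_v)$.

(3) $\Pic(\bar X)$ is torsion free.
\end{cor}

\begin{proof}
Under (3) we have $\Pic^\tau(\bar X)=0$, so $\Br_\tau(X)$ consists of
constant classes. Then (1) follows from Theorem \ref{main}. Each Brauer
class is locally constant on every $X(k_v)$ and is zero on $X(k_v)$ for
almost all $v$. Thus (1) implies (2).

Assume (2), and suppose that $M=\Pic(\bar X)[\ell]\neq0$ for a prime
$\ell$. By \cite[Theorem 6.1.2]{Sk}, the set $X(\A_k)^{\Br}$ is covered
by the images of the adelic points of finitely many torsors $X_j\to X$ of
type $M\hookrightarrow\Pic(\bar X)$. They are geometrically integral.
Over some finite extension $L/k$ they become isomorphic to each other and
their structure group becomes constant. Let $v\notin S$ be a place of
good reduction for these torsors that splits completely in $L$, and let
$\F_v$ be its residue field. By (2), every point of $X(k_v)$ lifts to
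$X_1(k_v)$. So the reductions satisfy
$\#X_1(\F_v)=\#M\cdot\#X(\F_v)$. For $v$ of large norm this contradicts
the Lang--Weil estimate.
\end{proof}

\begin{rem}
Theorem \ref{index} does not prove that $\Br(X)/\Br_1(X)$ is finite,
since it says nothing about the size of $\Br_c(X)$. Nor does the proof of
Theorem \ref{main} give an algorithm for finding $B$.
\end{rem}

\section{Approximation of zero-cycles}

Let $(z_v)\in\prod_v\CH_0(X_{k_v})$ be orthogonal to $\Br(X)$, that is,
$\sum_v\alpha(z_v)=0$ for all $\alpha\in\Br(X)$. Colliot-Th\'el\`ene
\cite{CT99} conjectured that for every $n\geq1$ there is a cycle
$z\in\CH_0(X)$ that has the same class as $z_v$ in
$H^{2d}(X_{k_v},\mu_n^{\otimes d})$ for all finite $v$. For curves whose
Jacobian has finite Tate--Shafarevich group, this goes back to Saito
\cite{Sa}. In any dimension we obtain it up to a factor that depends only
on $X$.

\begin{thm}\label{cycles}
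Suppose that the Tate--Shafarevich group of $A$ is finite, as is the case
when $H^1(X,\mathcal O_X)=0$. Then there is an integer $M\geq1$ with the
following property. For every family $(z_v)$ orthogonal to $\Br(X)$ and
every $n\geq1$, there is $z\in\CH_0(X)$ that has the same class as $Mz_v$
in $H^{2d}(X_{k_v},\mu_n^{\otimes d})$ for all finite $v$.

In particular, the conjecture holds for $X$ and all $n$ prime to $M$.
\end{thm}

\begin{proof}
For finite $v$, Poincar\'e duality and local duality show that
$H^{2d}(X_{k_v},\mu_n^{\otimes d})$ is dual to $H^2(X_{k_v},\mu_n)$. On
cycle classes this pairing is the evaluation of Brauer classes (see
\cite{Sa}). So it suffices to find $z$ with $\alpha(z)=M\alpha(z_v)$ for
all finite $v$ and all $\alpha\in\Br(X_{k_v})[n]$.

Fix a closed point $x$ of $C$, of degree $b$. Then
$bJ(F)\subseteq A_0(C_F)$ for every field $F\supseteq k$, because
$J(F)/A_0(C_F)$ embeds in the kernel of $\Br(F)\to\Br(C_F)$. Let $N$ be
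given by Theorem \ref{local} for $\delta=1$, and put $M=2b^2mN$.

Orthogonality to $\Br(k)$ forces the cycles $z_v$ at the finite places to
have a common degree $l$. Put
$$y_v=2(bz_v-l[x])\in A_0(X_{k_v})$$
for finite $v$, and $y_v=0$ for archimedean $v$. The family $(y_v)$ is
again orthogonal to $\Br(X)$. Since $H^3(k,\G_m)=0$, the map $r$ is
surjective over $k$. Lemma \ref{alg} (1) now gives
$$\sum_v\langle\alb y_v,a\rangle_A=0
\qquad\text{for all }a\in H^1(k,A^\vee).$$
The Tate--Shafarevich group is finite, so the Cassels--Tate exact
sequence \cite[I, \S6]{Mi} shows that $(\alb y_v)$ comes from the
profinite completion of $A(k)$. Hence there are $P\in A(k)$ and
$Q_v\in A(k_v)$ with $\alb y_v=P+nQ_v$ for all finite $v$.

Let $y=i_*(b\,s(P))\in A_0(X)$. By Lemma \ref{corr} (2),
$$b\,\pi_*y_v-y=n\cdot i_*(b\,s(Q_v))\in nA_0(X_{k_v}).$$
For $\alpha\in\Br(X_{k_v})[n]$, this relation, (\ref{proj}) and Theorem
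\ref{local} give
$$N\alpha(y)=bN\,\alpha(\pi_*y_v)=bmN\,\alpha(y_v)
=M\alpha(z_v)-2blmN\,\alpha([x]).$$
Thus $z=Ny+2blmN[x]$ has the required property. If $n$ is prime to $M$,
multiply $z$ by an inverse of $M$ modulo $n$.
\end{proof}

We end with surfaces in $\mathbb P^3$. In degree at least five, the
finiteness of their Brauer group modulo constants is not known in
general.

\begin{exa}
Let $X\subset\mathbb P^3_k$ be a smooth surface of any degree. Call two
adelic points $(x_v)$ and $(x_v')$ equivalent if
$\alpha(x_v)=\alpha(x_v')$ for all $v$ and all $\alpha\in\Br(X_{k_v})$.
Then $X(\A_k)$ consists of finitely many equivalence classes, each of
them is open and closed, and $X(\A_k)^{\Br}$ is a union of some of them.
Moreover, Colliot-Th\'el\`ene's conjecture holds for $X$ and all $n$
prime to a fixed integer.
\end{exa}

\begin{proof}
Here $A=0$ and $t=1$, so $T(X_{k_v})=A_0(X_{k_v})$. By Corollary
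\ref{finite}, the group $\prod_v\overline T(X_{k_v})$ is finite.
Equivalence is therefore tested by finitely many local Brauer classes at
finitely many places. Each of them is a locally constant function with
finitely many values, and the first assertion follows. The second is a
case of Theorem \ref{cycles}.
\end{proof}

\end{document}
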